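\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{problem*}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\nf}{\operatorname{nf}}

\title{Sphere asymptotics and Perron growth rates for arbitrary generating sets of free and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every finite symmetric generating set of a non-abelian free group, the number of elements of length $n$ is asymptotic to $c\lambda^n$, with exponentially small relative error, and the growth rate $\lambda$ is a Perron number. The same holds for closed orientable surface groups of genus at least two, and more generally for all non-elementary hyperbolic groups that are residually torsion-free nilpotent. Both conclusions are known to fail for some virtually free groups.

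It follows that in these groups the uniform measures on spheres converge to a Patterson--Sullivan measure, and that the normal form of a random element satisfies a first-order convergence law.

The proof shows that the dominant components of an automaton for geodesic normal forms are aperiodic. Its main ingredient is a word, built with the help of a nilpotent quotient, along which certain parallel geodesics are forced to meet.
\end{abstract}

\section{Introduction}

This paper has two aims. The first is to determine the asymptotic size of spheres in free groups, surface groups and related groups, for an arbitrary generating set. The second is to show that the corresponding growth rates are Perron numbers. Both aims reduce to excluding periodic behaviour in a finite automaton.

Let $G$ be a group with a finite generating set $S$. We always assume that $S=S^{-1}$ and $1\notin S$. Write $|g|$ for the word length of $g$, and set
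\[
\sigma_n=|\{g\in G:|g|=n\}|,\qquad \lambda=\lim_{n\to\infty}\sigma_n^{1/n}.
\]
For a free basis of a free group these numbers are easy to compute. For a general generating set of the same group, an element may have exponentially many geodesic spellings, and the shortest route through one part of it may depend on parts that are far away. No formula for $\sigma_n$ is then available.

We first review what is known about $\sigma_n$ and $\lambda$, and then state our results.

\subsection{Growth in hyperbolic groups}

Suppose that $G$ is hyperbolic and \emph{non-elementary}, that is, not virtually cyclic. By the work of Cannon~\cite{Cannon}, the series $\sum_n\sigma_nx^n$ is rational for every $S$. Coornaert~\cite{Coornaert} proved that $\sigma_n/\lambda^n$ stays between two positive constants. Together these results imply that there is an integer $p\geq1$ such that $\sigma_n/\lambda^n$ converges along each residue class modulo $p$. Counting arguments in hyperbolic groups have to allow for this period, see for example Calegari and Fujiwara~\cite{CF}.

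The period can really occur. In $\mathrm{PSL}_2(\Z)=\langle a,b\mid a^2,b^3\rangle$ with $S=\{a,b,b^{-1}\}$, we have $\sigma_{2k}=2\cdot2^{k}$ and $\sigma_{2k+1}=3\cdot2^k$ for $k\geq1$. Thus $\sigma_{n+1}/\sigma_n$ alternates between $3/2$ and $4/3$; see Grigorchuk and de la Harpe~\cite{GH} for this example and related problems. For actions on $\mathrm{CAT}(-1)$ spaces, Roblin~\cite{Roblin} obtains asymptotic formulae without oscillation when the length spectrum is non-arithmetic. This mechanism is not available for word metrics, which take integer values.

\subsection{Overview of the arithmetic of growth rates}

A \emph{Perron number} is a real algebraic integer greater than $1$ whose other Galois conjugates all have strictly smaller absolute value. In the example above $\lambda=\sqrt2$, which is not a Perron number.

Positive results are known for particular generating sets. Cannon and Wagreich~\cite{CW} showed that the growth rates of surface groups in their standard generators are Salem numbers, and hence Perron numbers. Kellerhals and Perren~\cite{KP} conjectured the Perron property for cocompact hyperbolic Coxeter groups in their standard generators. Kolpakov and Talambutsa~\cite{KT} proved it for right-angled Coxeter and Artin groups of exponential growth, again in the standard generators, by showing that an explicit automaton is primitive. When $S$ is allowed to vary, Fujiwara and Sela~\cite{FS} proved that the growth rates of a non-elementary hyperbolic group form a well-ordered set.

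These results leave the following problem open. We know of no earlier answer to either question, even in rank two.

\begin{problem*}
Let $S$ be an arbitrary finite generating set of a non-abelian free group, or of a closed orientable surface group of genus at least two. Must $\sigma_n/\lambda^n$ converge? Must $\lambda$ be a Perron number?
\end{problem*}

Since $\mathrm{PSL}_2(\Z)$ is virtually free, the answer cannot follow from the large-scale geometry of $G$ alone.

\subsection{Contributions of this paper}

We answer both questions affirmatively. A group is \emph{residually torsion-free nilpotent} if each non-trivial element survives in some torsion-free nilpotent quotient. Given an order on $S$, the \emph{shortlex form} of $g$ is the lexicographically first geodesic word representing $g$. First-order sentences about words may quantify over positions, compare positions, and test the letter at a position.

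\begin{thm}\label{thm:main}
Let $G$ be a non-elementary hyperbolic group that is residually torsion-free nilpotent, and let $S$ be any finite symmetric generating set of $G$.
\begin{enumerate}
\item There exist $c>0$ and $0<\theta<\lambda$ such that
\[
\sigma_n=c\lambda^n+O(\theta^n).
\]
In particular, $\sigma_{n+1}/\sigma_n\to\lambda$.
\item The growth rate $\lambda$ is a Perron number.
\item The uniform probability measures on the spheres $\{g:|g|=n\}$ converge weakly on $G\cup\partial G$ to a Patterson--Sullivan measure.
\item For every first-order sentence $\Phi$ about words over $S$, the proportion of elements of length $n$ whose shortlex form satisfies $\Phi$ converges as $n\to\infty$.
\end{enumerate}
\end{thm}

Free groups are residually torsion-free nilpotent by a theorem of Magnus~\cite{Magnus}. Hence so are all residually free groups, including closed orientable surface groups~\cite{Baumslag} and limit groups. The same is true of subgroups of right-angled Artin groups~\cite{DK}. By the results of Haglund and Wise~\cite{HW} and Agol~\cite{Agol}, the theorem therefore also applies to a finite-index subgroup of every non-elementary cocompactly cubulated hyperbolic group.

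We deduce Theorem~\ref{thm:main} from a criterion that concerns only the generators which are extremal in one direction.

\begin{thm}\label{thm:criterion}
Let $G$ be a torsion-free non-elementary hyperbolic group with a finite symmetric generating set $S$. Let $\varphi:G\to\Z$ be a non-zero homomorphism, and let $T\subseteq S$ consist of the generators at which $\varphi|_S$ is largest. Suppose that some homomorphism from $G$ to a torsion-free nilpotent group is injective on $T$. Then all four conclusions of Theorem~\ref{thm:main} hold.
\end{thm}

The last hypothesis is automatic when $|T|=1$.

The proof runs as follows. Every word over $T$ is geodesic, and a geodesic that runs alongside such a word uses only boundedly many letters outside $T$. In Section~\ref{sec:merging} we construct a word over $T$ along which any two nearby $T$-paths with the same values of $\varphi$ must meet. In Section~\ref{sec:components} we show that if $w$ is a word over $T$ beginning with this word, then each dominant component of the automaton contains a closed walk of the same length as $w$. We can choose such words of two consecutive lengths, so the component is aperiodic. Section~\ref{sec:proofs} derives the theorems.

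Several ingredients are known. The automaton is a variant of Cannon's~\cite{Cannon}. Lemma~\ref{lem:everything} appears in the work of Gou\"ezel, Math\'eus and Maucourant~\cite{GMM}, building on Arzhantseva and Lysenok~\cite{AL}. Generators that are extremal for a homomorphism are a standard tool for virtually abelian groups, see Neumann and Shapiro~\cite{NS}. The passage from aperiodicity to a first-order convergence law uses a lemma of Markstr\"om and R\"aty~\cite{MR}.

\section{Preliminaries}

Throughout, $G$ is a non-elementary hyperbolic group and $d$ is the word metric of $S$. We write $B_r=\{g:|g|\leq r\}$. Paths are paths in the Cayley graph, whose edge from $g$ to $gs$ is labelled $s$. We use the same symbol for a word and the element it represents, and write $\ell(u)$ for the number of letters in a word $u$.

\subsection{Hyperbolic groups}

For background we refer to~\cite{BH}. Fix an integer $\kappa\geq1$ such that each vertex on a side of a geodesic quadrilateral is within distance $\kappa$ of a vertex on one of the other three sides. This has the following consequence.

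\begin{lem}\label{lem:fellow}
Let $\alpha$ and $\beta$ be geodesics whose initial vertices are within distance $c$ of each other, and likewise for their final vertices. Then every vertex of $\alpha$ is within $c+\kappa$ of a vertex of $\beta$. Moreover, every vertex of $\alpha$ at distance more than $c+\kappa$ from both ends of $\alpha$ is within $\kappa$ of a vertex of $\beta$.
\end{lem}

\begin{proof}
Complete $\alpha$ and $\beta$ to a quadrilateral by two sides of length at most $c$. A vertex within $\kappa$ of one of these two sides is within $c+\kappa$ of an end of $\alpha$ and of an end of $\beta$.
\end{proof}

We also use four standard facts.
\begin{enumerate}
\item[(H1)] For each $e$ there is $e'$ such that if $|v|+d(v,g)\leq|g|+e$, then every geodesic from $1$ to $g$ has a vertex within $e'$ of $v$~\cite{BH}.
\item[(H2)] There is $c_0$ such that for all $x,y\in G$ there is $b\in B_{c_0}$ with $|xby|\geq|x|+|y|-c_0$; see~\cite{AL,GMM}.
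\item[(H3)] We have $\lambda>1$, and $\sigma_n/\lambda^n$ is bounded above and below by positive constants~\cite{Coornaert}.
\item[(H4)] If $G$ is torsion-free, then the centraliser of each non-trivial element is infinite cyclic~\cite{BH}.
\end{enumerate}

\subsection{Normal forms and their automaton}

Fix an order on $S$. We define a geodesic word $\nf(g)$ for each $g\in G$ recursively. The word $\nf(1)$ is empty. For $g\neq1$, let $s$ be the least generator with $|gs^{-1}|=|g|-1$, and put $\nf(g)=\nf(gs^{-1})s$. The language $L=\{\nf(g):g\in G\}$ is closed under taking prefixes, and it has $\sigma_n$ words of length $n$. By definition,
\begin{equation}\label{eq:extension}
\nf(h)t\in L\iff |ht|=|h|+1\ \text{ and }\ |hts^{-1}|\neq|h|\ \text{ for all }s<t.
\end{equation}

Put $K=\kappa+2$. The \emph{profile} of $g$ is the function $\delta_g:B_K\to\Z$ given by $\delta_g(y)=|gy|-|g|$. The \emph{future} of $g$ is the set of words $F(g)=\{u:\nf(g)u\in L\}$.

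\begin{lem}\label{lem:profile}
If $\delta_g=\delta_{g'}$, then $F(g)=F(g')$.
\end{lem}

\begin{proof}
Both futures are closed under prefixes and contain the empty word. It is therefore enough to show that if $u\in F(g)\cap F(g')$ and $t\in S$, then $ut$ lies in both futures or in neither.

The element $g$ lies on a geodesic from $1$ to $gu$. If $x\in B_2$, then by Lemma~\ref{lem:fellow} every geodesic from $1$ to $gux$ meets $gB_K$. Hence
\[
|gux|-|g|=\min_{y\in B_K}\bigl(\delta_g(y)+|y^{-1}ux|\bigr).
\]
The same formula holds for $g'$. Thus $|gux|-|gu|=|g'ux|-|g'u|$ for all $x\in B_2$, and the assertion follows from~\eqref{eq:extension}.
\end{proof}

There are finitely many profiles, and hence finitely many futures. Let $\cA$ be the automaton whose states are the futures. Its initial state is $F(1)$, all states are accepting, and for each letter $t\in F(g)$ there is an edge labelled $t$ from $F(g)$ to $F(gt)=\{u:tu\in F(g)\}$. This automaton accepts $L$, and the word $\nf(g)$ leads to the state $F(g)$. The label of any walk in $\cA$ is a geodesic word. Distinct walks from the same state represent distinct elements of $G$.

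By a \emph{component} we mean a strongly connected component that contains an edge. Its \emph{period} is the greatest common divisor of the lengths of its closed walks, and it is \emph{aperiodic} if the period is $1$. Since all states are reachable and accepting, the transition matrix of $\cA$ has spectral radius $\lambda$. A component is \emph{dominant} if its own transition matrix has spectral radius $\lambda$. At least one component is dominant.

\subsection{Extremal paths}

Let $\varphi:G\to\Z$ be a non-zero homomorphism. Put
\[
m=\max_{s\in S}\varphi(s)\geq1,\qquad T=\{s\in S:\varphi(s)=m\}.
\]
A \emph{$T$-word} is a word over $T$, and a \emph{$T$-path} is a path labelled by a $T$-word. As $S$ is symmetric, $|\varphi(g)|\leq m|g|$ for all $g$. Hence every $T$-path is geodesic. Also, for every word $u$ over $S$,
\begin{equation}\label{eq:defect}
\text{at most }m\ell(u)-\varphi(u)\text{ letters of }u\text{ lie outside }T.
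\end{equation}

\section{Constructing a merging word}\label{sec:merging}

We begin by describing nearby $T$-paths in algebraic terms.

\begin{definition}
Let $T$ and $Y$ be finite non-empty subsets of a group, and let $w=s_1\dots s_r$ be a word over $T$. A \emph{$Y$-companion} of $w$ is a sequence $y_0,\dots,y_r\in Y$ such that
\[
t_i:=y_{i-1}^{-1}s_iy_i\in T\qquad(1\leq i\leq r).
\]
We call $t_1,\dots,t_r$ the \emph{letters} of the companion.
\end{definition}

Thus if $a_0,\dots,a_r$ is a path labelled $w$, then $a_0y_0,\dots,a_ry_r$ is a path labelled $t_1\dots t_r$. In the setting of the previous subsection, $\varphi(y_i)$ does not depend on $i$.

\begin{definition}
A non-empty $T$-word $w$ is \emph{merging} if any two $B_{2\kappa}$-companions $(y_i)$ and $(y'_i)$ of $w$ with $\varphi(y_0)=\varphi(y'_0)$ satisfy $y_i=y'_i$ for some $i$.
\end{definition}

This notion is modelled on synchronising words for automata. The purpose of this section is to prove the following result.

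\begin{proposition}\label{prop:merging}
Under the hypotheses of Theorem~\ref{thm:criterion}, a merging word exists.
\end{proposition}

\subsection{Companions in nilpotent groups}

Given $s\in T$ and a companion of $s_1\dots s_r$, we say that the index $i$ is \emph{$s$-steady} if $s_i=t_i=s$ and $y_{i-1}=y_i$.

\begin{lem}\label{lem:nilpotent}
Let $N$ be a finitely generated torsion-free nilpotent group, and let $T,Y\subseteq N$ be finite and non-empty. Then there is $s\in T$ with the following property. For every $R\geq1$ there is a word $w$ over $T$ such that, for any two $Y$-companions of $w$, some $R$ consecutive indices are $s$-steady for both.
\end{lem}

\begin{proof}
We use induction on the nilpotency class. If $N$ is trivial, take $w=s^R$, where $s$ is the only element of $T$.

Otherwise let $Z$ be the centre of $N$. It is a finitely generated free abelian group, and $N/Z$ is torsion-free nilpotent of smaller class; see~\cite[Section 5.2]{Robinson}. We denote images in $N/Z$ by a bar. Let $\bar s\in\bar T$ be the element that the inductive hypothesis provides for $\bar T$ and $\bar Y$, and let $T_0$ be the set of elements of $T$ that map to $\bar s$.

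Fix $t_*\in T_0$ and an injective homomorphism $\psi:Z\to\mathbb{R}$. The function $f(t)=\psi(t_*^{-1}t)$ is injective on $T_0$. Let $s$ and $s'$ be the elements of $T_0$ at which $f$ is largest and smallest respectively. They may coincide, and they do not depend on $R$.

Given $R$, put $M=2|Y|R$ and $v=s^M(s')^M$. Let $\bar w$ be the word given by the inductive hypothesis with $4M$ in place of $R$. We lift $\bar w$ to a word $w$ over $T$. Each maximal run of the letter $\bar s$ is lifted to the prefix of $vvv\dots$ of the same length, and all other letters are lifted arbitrarily.

Consider two $Y$-companions of $w$. Their images are $\bar Y$-companions of $\bar w$, so some $4M$ consecutive indices are $\bar s$-steady for both images. These indices lie in a single run of $\bar s$. Hence they include an interval $J=\{j+1,\dots,j+2M\}$ on which $w$ spells $v$.

\begin{claim}\label{claim:steady}
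For each of the two companions, at most $|Y|-1$ of the indices $j+1,\dots,j+M$ fail to be $s$-steady.
\end{claim}

\begin{proof}
Let the companion be $(y_i)$, with letters $t_i$, and put $y=y_j$. Since $J$ is steady modulo $Z$, we have $s_i,t_i\in T_0$ for $i\in J$, and we can write $y_i=yz_i$ with $z_i\in Z$ for $j\leq i\leq j+2M$. For the same reason, the commutator $k=y^{-1}t_*^{-1}yt_*$ lies in $Z$. As $Z$ is central, the relation $y_i=s_i^{-1}y_{i-1}t_i$ becomes
\[
z_i=z_{i-1}\,k\,(t_*^{-1}s_i)^{-1}(t_*^{-1}t_i).
\]
Writing $x_i=\psi(z_i)$, we obtain
\begin{equation}\label{eq:drift}
x_i-x_{i-1}=\psi(k)+f(t_i)-f(s_i)\qquad(i\in J).
\end{equation}
Note that the numbers $x_i$ take at most $|Y|\leq M$ distinct values.

On the first half of $J$ we have $s_i=s$, so $x_i-x_{i-1}\leq\psi(k)$. If $\psi(k)<0$, this produces $M+1$ distinct values, which is impossible. On the second half we have $s_i=s'$, so $x_i-x_{i-1}\geq\psi(k)$, and this excludes $\psi(k)>0$. Hence $\psi(k)=0$.

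It follows that $x_j,\dots,x_{j+M}$ is non-increasing, so it decreases at most $|Y|-1$ times. At every other index $i$ in the first half we have $x_i=x_{i-1}$, and therefore $y_i=y_{i-1}$. By~\eqref{eq:drift} we then also have $f(t_i)=f(s)$, so $t_i=s$.
\end{proof}

By Claim~\ref{claim:steady}, at most $2|Y|-2$ indices in the first half of $J$ fail to be $s$-steady for both companions. Divide this half into $2|Y|$ intervals of length $R$. One of them contains no such index, as required.
\end{proof}

\subsection{Returning to the hyperbolic group}

\begin{proof}[Proof of Proposition~\ref{prop:merging}]
Let $\pi:G\to N$ be a homomorphism to a torsion-free nilpotent group that is injective on $T$. Replacing $N$ by $\pi(G)$, we may assume that $N$ is finitely generated. Put $Y=B_{2\kappa}$, and apply Lemma~\ref{lem:nilpotent} to $\pi(T)$ and $\pi(Y)$ with $R=|Y|$. Let $s\in T$ and the $T$-word $w=s_1\dots s_r$ be the unique lifts of the resulting letter and word.

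Let $(y_i)$ and $(y'_i)$ be $Y$-companions of $w$ with $\varphi(y_0)=\varphi(y'_0)$, and denote their letters by $t_i$ and $t'_i$. Their images in $N$ are both steady on some interval $\{j+1,\dots,j+R\}$. Since $\pi$ is injective on $T$, we have $s_i=t_i=t'_i=s$ in $G$ throughout this interval. Hence
\[
y_{j+i}=s^{-i}y_js^{i}\qquad(0\leq i\leq R).
\]
These $R+1$ elements lie in $Y$, so two of them are equal. Thus $y_j$ commutes with a positive power of $s$. The same holds for $y'_j$, so both elements lie in the centraliser $H$ of $s^k$ for some $k\geq1$.

By (H4) the group $H$ is infinite cyclic. As $\varphi(s^k)=km\neq0$, the map $\varphi$ is injective on $H$. Finally $\varphi(y_j)=\varphi(y_0)=\varphi(y'_0)=\varphi(y'_j)$, and so $y_j=y'_j$.
\end{proof}

\subsection{Paths along a periodic ray}

We use merging words through the next lemma. Let $w$ be a $T$-word of length $n$ that begins with a merging word. Let $a_0,a_1,\dots$ be a ray labelled $www\dots$, and put $z=a_0wa_0^{-1}$. Then $za_i=a_{i+n}$ for all $i\geq0$.

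\begin{lem}\label{lem:repeat}
Suppose that a $T$-path $\beta$ has a vertex within $\kappa$ of $a_i$ for every $i\in[i_0,i_1]$, where $i_1-i_0\geq3n+2\kappa$. Then $\beta$ has a vertex $b$ such that the vertex $n$ steps further along $\beta$ is $zb$.
\end{lem}

\begin{proof}
Index the vertices $b_j$ of $\beta$ by an interval of integers in such a way that $\varphi(b_j)=\varphi(a_0)+mj+\rho$, where $0\leq\rho<m$ is fixed. If $d(a_i,b_j)\leq\kappa$, then $|m(j-i)+\rho|\leq m\kappa$, and so $|j-i|\leq\kappa$. It follows that for every $i\in[i_0+\kappa,i_1-\kappa]$ the vertex $b_i$ exists, and $y_i:=a_i^{-1}b_i$ lies in $B_{2\kappa}$.

This range of indices contains $[jn,(j+2)n]$ for some $j$. Let $r\leq n$ be the length of the merging word. The sequences $(y_{jn+i})_{i=0}^r$ and $(y_{(j+1)n+i})_{i=0}^r$ are companions of the merging word, and $\varphi$ takes the value $\rho$ on both. Hence $y_i=y_{i+n}$ for some $i$. For this $i$ we have $b_{i+n}=a_{i+n}y_i=zb_i$.
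\end{proof}

\section{The dominant components are aperiodic}\label{sec:components}

In this section we prove the following result, in which $G$ may have torsion.

\begin{proposition}\label{prop:aperiodic}
Suppose that for some non-zero homomorphism $\varphi:G\to\Z$ there is a merging word. Then every dominant component of $\cA$ is aperiodic.
\end{proposition}

\subsection{Reading a given element in a dominant component}

We need to know that a dominant component cannot avoid the merging word. This follows from a known lemma~\cite{GMM,AL}, for which we give a short proof.

\begin{lem}\label{lem:everything}
There is an integer $c$ such that for every dominant component $C$ and every $h\in G$, some walk in $C$ has a label that represents an element of $B_chB_c$.
\end{lem}

\begin{proof}
Given $x,h,y\in G$, apply (H2) first to $h$ and $y$, obtaining $b'$, and then to $x$ and $hb'y$, obtaining $b$. The element $g(x,y):=xbhb'y$ satisfies
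\[
\bigl||g(x,y)|-|x|-|h|-|y|\bigr|\leq2c_0.
\]
Consequently
\begin{equation}\label{eq:positions}
|xb|\leq|x|+c_0,\qquad |x|+|h|-3c_0\leq|xbh|\leq|x|+|h|+c_0.
\end{equation}
By (H1), each of $x$, $xb$ and $xbh$ is within $c_1$ of a vertex of any geodesic from $1$ to $g(x,y)$, where $c_1$ does not depend on $x$, $h$ or $y$. We may take $c_0$ and $c_1$ to be integers. Put $c_2=2c_1+\kappa$ and $c=4c_0+2c_2$.

Suppose that the conclusion fails for $C$ and $h$. Then $|h|>c$, since otherwise the empty walk would do. Fix a state of $C$, and let $X_i$ be the set of labels of closed walks of length $i$ at that state. By the Perron--Frobenius theorem, there exist $\varepsilon>0$ and an integer $D\geq|h|+c_0+2c_1$ such that $|X_i|\geq\varepsilon\lambda^i$ for all positive multiples $i$ of $D$.

For $k\geq2$, consider all pairs
\[
(x,y)\in X_{jD}\times X_{(k-j)D},\qquad 1\leq j\leq k-1.
\]
There are at least $(k-1)\varepsilon^2\lambda^{kD}$ of them. Each $g(x,y)$ lies in the ball of radius $kD+|h|+2c_0$, which has $O(\lambda^{kD})$ elements by (H3). We therefore reach a contradiction for large $k$ once we show that only boundedly many pairs give the same element $g$.

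Fix a geodesic $\beta$ from $1$ to $g$. For a given $j$, the element $x$ has length $jD$ and is within $c_1$ of $\beta$. So there are boundedly many choices for $x$, $b$ and $b'$, and these determine $y$. It remains to show that $g$ determines $j$.

Suppose that $g=g(x,y)=g(x',y')$ with $|x'|\geq|x|+D$, and write $g=xbhb'y$ as above. Choose vertices $p_1,p_2,p_3$ of $\beta$ within $c_1$ of $xb$, $xbh$ and $x'$ respectively. By~\eqref{eq:positions} and the choice of $D$, both $p_1$ and $p_2$ lie on the part of $\beta$ between $1$ and $p_3$. By Lemma~\ref{lem:fellow}, the path from $1$ labelled $x'$ then has vertices $v_1,v_2$ with $d(v_1,xb)\leq c_2$ and $d(v_2,xbh)\leq c_2$. Using~\eqref{eq:positions} again, we get
\[
|v_2|-|v_1|\geq|h|-4c_0-2c_2>0.
\]
Thus $v_1^{-1}v_2\in B_chB_c$ is represented by a factor of $x'$. This factor is the label of a walk in $C$, contrary to our assumption.
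\end{proof}

\subsection{Finding closed walks of prescribed length}

\begin{proof}[Proof of Proposition~\ref{prop:aperiodic}]
Let $C$ be a dominant component, and let $w$ be a $T$-word of length $n$ that begins with a merging word. We show that $C$ contains a closed walk of length $n$. Since there are such words $w$ of two consecutive lengths, this proves the proposition.

\begin{claim}\label{claim:power}
There exist $k\geq1$, $x\in G$ and a closed walk in $C$ whose label $v$ is a $T$-word of length $kn$ representing $xw^kx^{-1}$.
\end{claim}

\begin{proof}
Let $M$ be large. By Lemma~\ref{lem:everything}, some walk in $C$ has a label $u$ that represents $bw^Mb'$, with $b,b'\in B_c$. Apply Lemma~\ref{lem:fellow} to the geodesic from $b$ labelled $w^M$ and the geodesic from $1$ labelled $u$. For each $0\leq j\leq M$ we obtain a prefix $u_j$ of $u$ and an element $x_j\in B_{c+\kappa}$ with $bw^j=u_jx_j$.

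The length of $u_j$ differs from $jn$ by at most $2c+\kappa$. So these lengths increase strictly as $j$ runs through the multiples of $4c+2\kappa+1$. If $M$ is large enough, there are two such multiples $j<j'$ for which $x_j=x_{j'}=:x$, and for which the walk is in the same state after $u_j$ and after $u_{j'}$. The part of the walk between these two points is closed. Its label $v$ represents $u_j^{-1}u_{j'}=xw^kx^{-1}$, where $k=j'-j$.

Every power of $v$ labels a walk, and so is geodesic. Hence $i\ell(v)=|xw^{ki}x^{-1}|=ikn+O(1)$ as $i\to\infty$, which gives $\ell(v)=kn$. Since $\varphi(v)=mkn$, it follows from~\eqref{eq:defect} that $v$ is a $T$-word.
\end{proof}

Choose $g\in G$ such that this closed walk starts at the state $F(g)$, and let $\gamma$ be the ray from $g$ labelled $vvv\dots$. The normal form of each vertex of $\gamma$ is $\nf(g)$ followed by a prefix of $vvv\dots$. Thus the futures of the successive vertices of $\gamma$ form a walk in $C$.

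Let $a_0,a_1,\dots$ be the ray from $a_0=gx$ labelled $www\dots$, and put $z=a_0wa_0^{-1}$. Then $z^k=gvg^{-1}$, so left multiplication by $z^k$ moves each vertex of $\gamma$ forward by $kn$ steps. It remains to pass from $z^k$ to $z$.

\begin{claim}\label{claim:shift}
For every $h\in G$ we have $|z^{j+1}h|=|z^jh|+n$ for all sufficiently large $j$.
\end{claim}

\begin{proof}
In this proof the implied constants may depend on $h$ and on the objects fixed above, but not on $i$ or $j$. The ray $(a_i)$ is geodesic, so $|a_i|=i+O(1)$. Also $d(z^jh,a_{jn})=d(h,a_0)$. Hence the integers
\[
e_j:=|z^jh|-jn
\]
are bounded. It suffices to show that $e_{j+1}\leq e_j$ for all large $j$, since the sequence is then eventually constant.

Let $\beta$ be a geodesic from $1$ to $z^jh$. Its length is $jn+O(1)$, and $\varphi(z^jh)=mjn+O(1)$. By~\eqref{eq:defect}, only $O(1)$ edges of $\beta$ have labels outside $T$.

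The ends of $\beta$ are within $O(1)$ of $a_0$ and $a_{jn}$. By Lemma~\ref{lem:fellow}, for all but $O(1)$ indices $i\in[0,jn]$ the vertex $a_i$ is within $\kappa$ of a vertex of $\beta$. The position of this vertex along $\beta$ is $i+O(1)$. Discard the exceptional indices, and also the indices within a sufficiently large constant of the position of an edge with label outside $T$. The remaining indices form $O(1)$ intervals of total length $jn-O(1)$. For each interval, the corresponding vertices of $\beta$ lie on a single $T$-subpath.

If $j$ is large, one of these intervals is long enough for Lemma~\ref{lem:repeat}. So $\beta$ has vertices $b$ and $zb$ with $|zb|=|b|+n$. Therefore
\[
|z^{j+1}h|\leq|zb|+d(zb,z^{j+1}h)=n+|b|+d(b,z^jh)=n+|z^jh|,
\]
which says that $e_{j+1}\leq e_j$.
\end{proof}

For each $j$, the vertex $a_{jkn}=z^{jk}gx$ is within $|x|$ of the vertex $z^{jk}g$ of $\gamma$. By Lemma~\ref{lem:fellow}, every $a_i$ with $i$ large is within $\kappa$ of a vertex of $\gamma$. Since $\gamma$ is a $T$-path, Lemma~\ref{lem:repeat} gives a vertex $b$ of $\gamma$ such that $zb$ lies $n$ steps further along $\gamma$. Applying powers of $z^k$, we see that for every $j\geq0$ the vertex $z^{jk+1}b$ lies $n$ steps after $z^{jk}b$ on $\gamma$.

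Now apply Claim~\ref{claim:shift} to the finitely many elements $h=by$ with $y\in B_K$. For large $j$ we get
\[
|z^{jk+1}by|=|z^{jk}by|+n\qquad\text{for all }y\in B_K.
\]
Hence $z^{jk}b$ and $z^{jk+1}b$ have the same profile, and by Lemma~\ref{lem:profile} they have the same future. The part of $\gamma$ between them therefore gives a closed walk of length $n$ in $C$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

For the logical statement we need two further results. Call a complete deterministic automaton $\cB$ \emph{counter-free} if there is $M$ such that, from any state and for any word $u$, the words $u^M$ and $u^{M+1}$ lead to the same state. The words satisfying a given first-order sentence are accepted by a counter-free automaton; see~\cite[Chapter VI]{Straubing}. The second result is the following.

\begin{lem}[Markstr\"om and R\"aty {\cite[Section 5.1]{MR}}]\label{lem:product}
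Let $\cA'$ be a finite deterministic automaton, and let $\cB$ be a counter-free automaton over the same alphabet. Let $D$ be a component of $\cA'\times\cB$, and let $C$ be the component of $\cA'$ that contains the projection of $D$. Then the spectral radius of $D$ is at most that of $C$. If the two are equal and $C$ is aperiodic, then $D$ is aperiodic.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Propositions~\ref{prop:merging} and~\ref{prop:aperiodic}, all dominant components of $\cA$ are aperiodic, so their transition matrices are primitive. Every non-zero eigenvalue of the transition matrix of $\cA$ is an eigenvalue of one of its components. By the Perron--Frobenius theorem, all eigenvalues other than $\lambda$ therefore have absolute value less than some $\theta<\lambda$.

It follows that the number of walks of length $n$ from a state $q$ is $P_q(n)\lambda^n+O(\theta^n)$ for some polynomial $P_q$. This number is at most $\sigma_n$, so by (H3) each $P_q$ is a constant $c_q$. For the initial state the number equals $\sigma_n$, and (H3) shows that the constant is positive. This proves the first assertion.

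Next, $\lambda$ is an eigenvalue of the transition matrix of a dominant component, which is a primitive integer matrix. So $\lambda$ is an algebraic integer. Its other Galois conjugates are eigenvalues of the same matrix, and hence have smaller absolute value. This proves the second assertion.

For the third, let $\nu_n$ be the uniform measure on the sphere of radius $n$. For $g\in G$, let $U_g$ be the set of elements whose normal form begins with $\nf(g)$. By the estimate above,
\[
\nu_n(U_g)\longrightarrow\frac{c_{F(g)}}{c_{F(1)}}\,\lambda^{-|g|}.
\]
The sets $U_g$ with $|g|=k$ partition the elements of length at least $k$. Any two elements of one such set have Gromov product at least $k$ based at $1$. Hence, for a continuous function $f$ on the compact space $G\cup\partial G$, the oscillation of $f$ on these sets tends to $0$ uniformly as $k\to\infty$. So $\int f\,d\nu_n$ is a Cauchy sequence, and $\nu_n$ converges weakly to a probability measure $\nu$ on $\partial G$.

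Patterson--Sullivan measures are obtained as weak limits, as $x$ increases to $1/\lambda$, of the measures
\[
\frac{\sum_n\sigma_nx^n\nu_n}{\sum_n\sigma_nx^n}.
\]
The denominator tends to infinity by (H3), so these measures also converge to $\nu$.

Finally, let $\Phi$ be a first-order sentence, and let $\cB$ be a counter-free automaton for it. By Lemma~\ref{lem:product}, every component of $\cA\times\cB$ has spectral radius at most $\lambda$, and those with spectral radius $\lambda$ are aperiodic. As above, the number of words of length $n$ in $L$ that satisfy $\Phi$ is $(c_\Phi+o(1))\lambda^n$ for some $c_\Phi\geq0$. Thus $L$ satisfies the convergence law.

To pass to shortlex forms for an order $\prec$, define $L$ using the order in which $s<t$ means $s^{-1}\prec t^{-1}$. Then the shortlex form of $g^{-1}$ is obtained from $\nf(g)$ by reversing the word and inverting each letter. These operations preserve first-order definability, and inversion preserves each sphere. This proves the fourth assertion.
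\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A residually torsion-free nilpotent group is torsion-free. For any two distinct $s,t\in S$, choose a torsion-free nilpotent quotient in which $s^{-1}t$ survives. The product of these quotient maps is a homomorphism $\pi$ to a torsion-free nilpotent group, and it is injective on $S$.

The group $\pi(G)$ is finitely generated, nilpotent and infinite, so its abelianisation is infinite. Hence there is a non-zero homomorphism $\varphi:G\to\Z$, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{The remaining torsion-free groups}

The example of $\mathrm{PSL}_2(\Z)$ shows that it is not enough for the hypothesis of Theorem~\ref{thm:main} to hold in a subgroup of finite index. We do not know whether the conclusions hold for every torsion-free non-elementary hyperbolic group.

For groups with infinite abelianisation, Proposition~\ref{prop:aperiodic} shows that it would suffice to find a merging word. Nilpotent quotients enter our proof of Theorem~\ref{thm:criterion} only at that point. For groups with finite abelianisation there are no extremal generators, and our method does not apply.

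\end{document}
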